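\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\A{{\mathbb A}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cE{{\mathcal E}}
\def\tG{{\widetilde G}}
\def\tGa{{\widetilde\Gamma}}
\def\E{{\rm E}}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\Spin{{\rm Spin}}
\def\Ad{{\rm Ad}}
\def\rk{{\rm rank}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}
\title{Norm rigidity without bounded generation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an isotropic, simply connected, absolutely almost simple group over a number field. We show that on an $S$-arithmetic subgroup of $G$ of higher rank, every conjugation-invariant norm is discrete or has a profinite completion. This proves the isotropic number field case of a conjecture of Polterovich, Shalom and Shem-Tov, and covers all non-uniform irreducible lattices in higher rank semisimple Lie groups with finite center. We also prove their dichotomy for a family of cocompact arithmetic spin groups, which are not boundedly generated. Finally, for Dedekind domains we remove the bounded generation hypothesis from their theorem on $\E_n(A)$.
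\end{abstract}

\section{Introduction}
By Margulis' normal subgroup theorem, a normal subgroup of a higher rank arithmetic group is finite or of finite index. Polterovich, Shalom and Shem-Tov \cite{PSS} found a metric strengthening of this alternative for special linear groups, and conjectured that it holds for all higher rank $S$-arithmetic groups. Their proof rests on bounded generation, which is open for many of these groups and false for many others. The purpose of this paper is to prove the metric alternative by a method that does not need it.

\paragraph{Norms and the dichotomy property.}
A \emph{norm} on a group is the distance to the identity in a bi-invariant metric. Thus all our norms are conjugation-invariant.

\begin{defin}[\cite{PSS}]
A group has the \emph{dichotomy property} if its completion with respect to any non-discrete norm is compact. It has the \emph{strong dichotomy property} if all these completions are profinite.
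\end{defin}

Let $n\ge3$, and let $A$ be a domain whose non-zero ideals have finite index. The main result of \cite{PSS}, Theorem 1.8 there, says that if $\E_n(A)$ is boundedly generated by elementary matrices, then it has the strong dichotomy property, and that this property passes to its finite-index subgroups. Trost \cite{Tr} treated $\SL_2$ over rings of $S$-integers with infinitely many units, and indicated the extension to the other split Chevalley groups, again through bounded generation. Beyond the split and quasi-split groups of \cite{Ta}, bounded generation is known for certain orthogonal groups \cite{ER} and special linear groups over division algebras \cite{AM3}, but it is open for isotropic groups in general. For anisotropic groups it fails \cite{CRRZ}. Bounded width of conjugacy classes is a natural substitute. Avni and Meiri \cite{AM2} proved it, assuming the Generalized Riemann Hypothesis, for many anisotropic spin groups in at least $17$ variables.

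\paragraph{The main results -- isotropic groups.}
Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $\OO$ be the ring of $S$-integers. For a $K$-group $G$ put $\rk_SG=\sum_{v\in S}\rk_{K_v}G$. A subgroup of $G(K)$ is \emph{$S$-arithmetic} if it is commensurable with $G(\OO)$.

\begin{thm}\label{main}
Let $G$ be a simply connected, absolutely almost simple, $K$-isotropic group with $\rk_SG\ge2$. Then every $S$-arithmetic subgroup of $G(K)$ has the strong dichotomy property.
\end{thm}

This is the conjecture of \cite[Section 4, Question 1]{PSS} for all isotropic groups over number fields, including those of $K$-rank one.

\begin{cor}\label{lattice}
Let $\Lambda$ be a non-uniform irreducible lattice in a connected semisimple Lie group with finite center, no compact factors, and real rank at least two. Then $\Lambda$ has the strong dichotomy property. In particular, if $\Lambda$ is not residually finite, then all its norms are discrete.
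\end{cor}

For comparison, Shalom, Venkataramana and Willis \cite{SVW} recently proved a similar alternative for homomorphisms of non-uniform lattices in higher rank simple Lie groups into \emph{locally compact} groups. A norm completion is not known in advance to be locally compact, and this is the main difficulty here.

For Dedekind domains, in any characteristic, the hypothesis of bounded generation in \cite[Theorem 1.8]{PSS} can simply be deleted.

\begin{thm}\label{ded}
Let $A$ be a Dedekind domain, not a field, with finite residue fields, and let $n\ge3$. Then every finite-index subgroup of $\E_n(A)$ has the strong dichotomy property.
\end{thm}

\paragraph{The main results -- anisotropic groups.}
Groups without unipotent elements are singled out in \cite{PSS} as an especially difficult case. We settle a family of them, unconditionally.

\begin{thm}\label{spin}
Let $f$ be an anisotropic quadratic form over $K$ in at least $7$ variables, and let $G=\Spin(f)$. Assume that $\rk_SG\ge2$ and that $f$ does not have Witt index one at any real place. Then every $S$-arithmetic subgroup of $G(K)$ has the dichotomy property.
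\end{thm}

One example is $x_1^2+\dots+x_5^2-\sqrt2(x_6^2+x_7^2)$ over $\Z[\sqrt2]$, which gives cocompact lattices in $\Spin(5,2)$. Another is the sum of seven squares over $\Z[1/p]$. The strong dichotomy property fails for these groups, since $f$ is definite at some real place and they embed densely in a compact connected Lie group.

\paragraph{The method.}
We treat a non-discrete norm as the profinite topology is treated in the congruence subgroup problem. The norm gives a completion of $G(K)$, which is an extension of an adelic group by a kernel $C$. We show that $C$ is central, and that centrality forces compactness. The second step is not classical, because $C$ need not be locally compact or have any continuous characters. It rests on a splitting result for central extensions with an arbitrary Hausdorff kernel (Proposition \ref{split}).

Several ideas are borrowed. Deducing centrality from commuting local subgroups is due to Raghunathan \cite{Ra} and to Prasad and Rapinchuk \cite{PrR}. The proof of Proposition \ref{comm} is inspired by the treatment of $\SL_2$ in \cite{PrR}, and by Venkataramana's use of a Jacobson--Morozov subgroup together with the integral points of a Levi subgroup \cite{Ve}. For spin groups we follow Kneser's method \cite{Kn2}. Avni and Meiri \cite{AM1} gave an effective version of it, with constants depending on the distance from the center at the definite places. We need a variant in which this distance tends to zero. Finally, the flows in Proposition \ref{split} are the twist flows familiar from \cite{Go,PX}.

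\paragraph{Plan of the paper.}
Section \ref{sec2} reduces Theorems \ref{main} and \ref{spin} to the centrality of $C$. In Section \ref{sec3} we prove Theorem \ref{main}, Corollary \ref{lattice} and Theorem \ref{ded}. In Section \ref{sec4} we prove Theorem \ref{spin}. Section \ref{sec5} lists the cases that remain open. Appendix \ref{app} produces the small unipotent elements needed in Section \ref{sec3}.

We write ${}^gx=gxg^{-1}$ and $[g,x]=gxg^{-1}x^{-1}$. A \emph{central extension} is a continuous open surjection of Hausdorff groups with central kernel.

\section{Norm rigidity and central extensions}\label{sec2}
\subsection{Generalities}
Let $G$ be as in Theorem \ref{main} or Theorem \ref{spin}, and put $\Gamma=G(\OO)$. Let $S_0$ be the set of $v\in S$ with $G(K_v)$ compact, and let $S_1=S\setminus S_0$. The set $S_0$ consists of real places, and is empty if $G$ is isotropic. Let $\A$ be the restricted product of the $K_v$ over $v\notin S_1$. Put $\Omega=\prod_{v\notin S_1}\Omega_v$, where $\Omega_v=G(\OO_v)$ for $v\notin S$ and $\Omega_v=G(K_v)$ for $v\in S_0$. The word ``adelic'' refers to $\A$. We use the following facts.
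\begin{enumerate}
\item[(F1)] $G(K)$ is dense in $G(\A)$, so $\Gamma=G(K)\cap\Omega$ is dense in $\Omega$ (strong approximation, \cite[Theorem 7.12]{PlR}).
\item[(F2)] $\Gamma$ is finitely generated, and its finite-index subgroups are Zariski dense and have finite abelianization \cite{Ma,PlR}.
\item[(F3)] Every proper normal subgroup of $G(K)$ is central (see \cite{Gi} for isotropic groups and \cite{Kn1} for spin groups).
\end{enumerate}

Fix an $S$-arithmetic subgroup $\Lambda$ and a non-discrete norm on it, with open balls $B_\epsilon$. Let $\tau$ be the topology on $G(K)$ in which the basic identity neighborhoods are
\[
N\cap\bigcap_{\alpha\in\mathcal F}\alpha(B_\epsilon).
\]
Here $N\subset\Omega$ is a conjugation-invariant identity neighborhood, $\epsilon>0$, and $\mathcal F$ is a finite subset of the countable group ${\rm Aut}_K(G)$. This is a metrizable group topology. It is invariant under ${\rm Aut}_K(G)$ and finer than the adelic topology.

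\begin{lem}\label{tau}
The topology $\tau$ is non-discrete, and has a basis at $1$ consisting of $\Gamma$-invariant sets.
\end{lem}
\begin{proof}
Let $W$ be a basic neighborhood. Choose a finite-index subgroup $\Delta<\Gamma$ which lies in $\alpha(\Lambda)$ for all $\alpha\in\mathcal F$ and meets $Z(G)$ trivially. Since $\Delta$ normalizes $W$, the intersection of the $\Gamma$-conjugates of $W$ is a neighborhood.

The norms $\norm{\alpha^{-1}(\cdot)}$, and any norm inducing the topology of $\Omega$, restrict to non-discrete norms on $\Delta$. So it suffices to show that the sum of two non-discrete norms $\nu_1,\nu_2$ on $\Delta$ is non-discrete. Take $g_i\ne1$ with $\nu_i(g_i)<\delta$. By Zariski density, after conjugating $g_2$ we have $[g_1,g_2]\ne1$. Both norms of this commutator are less than $2\delta$.
\end{proof}

Let $\tG$ be the two-sided completion of $(G(K),\tau)$, and let $\tGa$ be the closure of $\Gamma$ in it. This is an open subgroup. By Lemma \ref{tau} its topology comes from a complete bi-invariant metric. We have a continuous homomorphism
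\[
\pi:\tG\to G(\A),\qquad \pi^{-1}(\Omega)=\tGa,\qquad C:=\ker\pi .
\]
If $\tGa$ is compact (profinite), then so is the closure of $\Lambda$ in $\tG$, and hence so is the norm completion of $\Lambda$, which is a quotient of that closure. Our task is therefore to study $\tGa$.

\begin{lem}\label{open}
The map $\pi:\tGa\to\Omega$ is open and surjective.
\end{lem}
\begin{proof}
The first step is similar to \cite[Section 3]{AM1}. Let $g\in\Gamma$ be non-central, and put $Q_v=\{{}^yg\cdot{}^zg^{-1}\mid y,z\in\Omega_v\}$. Let $d=\dim G$. Since the Lie algebra $\g$ is simple, there are $\Gamma$-conjugates $g_1,\dots,g_d$ of $g$ with $\sum(\Ad g_i-1)\g=\g$. So $(y_i)\mapsto\prod[g_i,y_i]$ is a submersion at the identity, and $Q_v^d$ is an identity neighborhood for every $v$. By Hensel's lemma, for almost all $v$ it contains the kernel of the reduction map $\Omega_v\to G(k_v)$, where $k_v$ is the residue field. For almost all $v$ the group $G(k_v)$ is quasisimple and the image of $Q_v$ contains a non-central conjugacy class. The covering numbers of such classes are bounded in terms of the rank \cite{EGH}. Hence there is $m$, depending only on $G$, such that $\prod_vQ_v^m$ is an identity neighborhood in $\Omega$.

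Every ball $D_r$ about $1$ in $\tGa$ contains non-central elements of $\Gamma$. By the above and (F1), $\overline{\pi(D_r)}$ is an identity neighborhood for every $r>0$. Given $y\in\overline{\pi(D_r)}$, choose inductively $x_i\in D_{r/2^i}$, $i\ge0$, with $\pi(x_0\cdots x_i)^{-1}y\in\overline{\pi(D_{r/2^{i+1}})}$. The product of the $x_i$ converges to an element of $D_{2r}$ which maps to $y$. Thus $\pi$ is open. Its image is an open dense subgroup, so it is onto.
\end{proof}

The rest of this section proves the following criterion.

\begin{thm}\label{crit}
Suppose that some non-central element of $G(K)$ centralizes $C$. Then $\tGa$ is compact. If $S_0$ is empty, then $\tGa$ is profinite.
\end{thm}

\subsection{Preparations for the proof of Theorem \ref{crit} -- local splitting}
For a central extension $\pi:\cE\to\cG$ and $a,b\in\cG$, let $\{a,b\}\in\cE$ be the commutator of any lifts of $a$ and $b$. It is continuous in $(a,b)$ because $\pi$ is open.

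\begin{prop}\label{split}
Let $\cG$ be a compact $p$-adic analytic group or a compact connected real Lie group, with semisimple Lie algebra $\g$. Let $\pi:\cE\to\cG$ be a central extension. Then $\pi$ has a continuous section $s$ near $1$ with $s(xy)=s(x)s(y)$ for all $x,y$ near $1$.
\end{prop}
\begin{proof}
In the $p$-adic case we may assume that $\cG$ is a uniform pro-$p$ group. Let $\langle\cdot,\cdot\rangle$ be the Killing form. There is an analytic conjugation-equivariant map $\ell:\cG\to\g$ whose image spans $\g$ and which satisfies
\begin{equation}\label{ell}
\{a,\exp(z\ell(a))\}=1\qquad(a\in\cG,\ z\in\Z_p\text{ or }\R).
\end{equation}
In the $p$-adic case take $\ell=\log$. Then \eqref{ell} holds for $z\in\Z$, and so by continuity. In the real case define $\ell$ by $\langle\ell(a),X\rangle={\rm tr}(\Ad a\circ{\rm ad}X)$. Its differential at $1$ is the identity. If $T$ is a maximal torus containing $a$, then $\ell(a)\in{\rm Lie}\,T$, and $\{T,T\}=1$ because $T$ has a dense cyclic subgroup.

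Let $\mathsf F$ be the free group on $a_1,b_1,\dots,a_m,b_m$, and put $\partial=\prod[a_i,b_i]$. On the manifold ${\rm Hom}(\mathsf F,\cG)=\cG^{2m}$ consider the maps
\[
\Phi(\rho)=\prod\{\rho(a_i),\rho(b_i)\},\qquad \varphi(\rho)=\pi\Phi(\rho)=\rho(\partial).
\]

\medskip\noindent\textbf{Claim.}
\emph{Suppose that $\rho_0(b_i)=1$ for all $i$, that $\rho_0(a_m)=1$, and that $\rho_0(a_1),\dots,\rho_0(a_{m-1})$ generate a dense subgroup. Then $\Phi=1$ on a neighborhood of $\rho_0$ in $\varphi^{-1}(1)$.}
\medskip

The claim implies the proposition. Indeed, let $x_1,\dots,x_r$ generate a dense subgroup of $\cG$. They fix no non-zero vector of $\g$, so $\sum(\Ad x_i-1)\g=\g$. Hence there are analytic maps $\beta_i$ near $1$ with $\beta_i(1)=1$ and $y=\prod[x_i,\beta_i(y)]$. Put $s(y)=\prod\{x_i,\beta_i(y)\}$. The claim with $m=3r+1$ gives $s(y_1)s(y_2)s(y_3)=1$ whenever $y_1y_2y_3=1$ and the $y_i$ are near $1$. Since $s(1)=1$, this is what we need.

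We prove the claim by finding enough flows which preserve $\Phi$.

\medskip\noindent\textbf{Step 1. The tangent space.}
Let $N$ be the normal closure of the $b_i$. The quotient $F=\mathsf F/N$ is free on the $a_i$ and acts on $\g$ through $\rho_0$. Let $F'=\langle a_1,\dots,a_{m-1}\rangle$, and abbreviate $\ell(\rho_0(w))$ to $\ell(w)$. Let $I\subset\Z F$ be the augmentation ideal. Put $M=I\otimes_{\Z F}\g\cong\g^m$, and let $\mu:M\to\g$ be the multiplication map.

A tangent vector at $\rho_0$ is a cocycle $\dot\rho:\mathsf F\to\g$. Its restriction to $N$ is an equivariant homomorphism. Define
\[
\kappa(\dot\rho)=\sum_i(a_i-1)\otimes\dot\rho(b_i)\in M.
\]
Then $d\varphi=\mu\kappa$ is onto, so $\varphi^{-1}(1)$ is a manifold near $\rho_0$. The kernel of $\kappa$ is the tangent space of the submanifold $R_0=\{\rho\mid\rho(b_i)=1\text{ for all }i\}$, on which $\Phi=1$.

\medskip\noindent\textbf{Step 2. The flows.}
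For every $w\in F'$ there is an automorphism $\theta$ of $\mathsf F$ which fixes $\partial$, preserves $N$, and satisfies $\theta(a_m)\equiv wa_m$ modulo $N$. To see this it suffices to treat $w=a_i$, $i<m$, by an automorphism that is the identity on $F'$ modulo $N$. Put
\[
c=a_mb_ma_m^{-1},\qquad Q=\prod_{i<j<m}[a_j,b_j],\qquad b^*=Qc^{-1}Q^{-1}b_i,\qquad h=Q^{-1}[a_i,b^*]^{-1}a_iQ.
\]
Replace $b_i$ by $b^*$, and then $a_m$ by $ha_m$. These are two elementary changes of basis. They preserve $\partial$ by the identity $[a,b]e={}^ae\cdot[a,e^{-1}b]$, applied with $e=QcQ^{-1}$.

Given $w$ and $\theta$, write $a_i'=\theta(a_i)$ and $b_i'=\theta(b_i)$. Let $\psi^w_z(\rho)$ agree with $\rho$ on this basis, except that it sends $b_m'$ to $\rho(b_m')\exp(z\ell(\rho(a_m')))$. Now $\Phi(\rho)$ is the value at $\partial$ of any lift of $\rho$ to $\cE$, so it can be computed in the primed basis. By \eqref{ell}, $\psi_z^w$ preserves $\Phi$.

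The map $\kappa$ can be computed in the primed basis as well. Indeed, $N^{ab}$ is a free $\Z F$-module, so $I\otimes N^{ab}\to N^{ab}$ is injective, and both $\sum(a_i-1)\otimes b_i$ and $\sum(a_i'-1)\otimes b_i'$ map to the class of $\partial$. Hence $\kappa$ sends the velocity of $\psi_z^w$ at $\rho_0$ to
\[
e_w=(wa_m-1)\otimes\ell(w).
\]

\medskip\noindent\textbf{Step 3. The $e_w$ span $\ker\mu$.}
Every linear functional on $M$ has the form $(\gamma-1)\otimes X\mapsto\langle u(\gamma),\gamma X\rangle$ for a cocycle $u:F\to\g$. If $u$ is a coboundary, the functional vanishes on $\ker\mu$. Suppose that it vanishes on all $e_w$. As $w$ fixes $\ell(w)$, this says
\[
\langle u(w),\ell(w)\rangle=-\langle u(a_m),\ell(w)\rangle\qquad(w\in F').
\]
The left side is a class function on $F'$, and the $\ell(w)$ span $\g$. So $u(a_m)$ is fixed by $F'$, whence $u(a_m)=0$ and both sides vanish.

Choose $w_j\in F'$ such that the $\ell(w_j)$ form a basis of $\g$. For all $w\in F'$ we have
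\[
\langle u(w),\ell(ww_j)\rangle=-\langle wu(w_j),\ell(ww_j)\rangle .
\]
When $\rho_0(w)\to1$, the right side tends to $0$ and the $\ell(ww_j)$ tend to a basis. Thus $u(w)\to0$. It follows that $u|_{F'}$ comes from a continuous cocycle on $\cG$. Such a cocycle is a coboundary. In the real case this follows by averaging. In the $p$-adic case the cocycle is analytic, so Whitehead's lemma applies on an open subgroup, and one averages over its cosets. Since $u(a_m)=0$ and $a_m$ acts trivially, $u$ is a coboundary on $F$.

Finally choose $w_1,\dots,w_k$ whose $e_{w_j}$ span $\ker\mu$. The map $(\rho,z_1,\dots,z_k)\mapsto\psi_{z_1}^{w_1}\cdots\psi_{z_k}^{w_k}(\rho)$, with $\rho\in R_0$, is a submersion into $\varphi^{-1}(1)$ at $(\rho_0,0)$. On its image $\Phi=1$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}
The centralizer of $C$ in $G(K)$ is normal, so by (F3) and density $C$ is central. By Lemma \ref{open}, $\tGa\to\Omega$ is a central extension. The set $X=\{\{a,b\}\mid a,b\in\Omega\}$ of commutators of $\tGa$ is therefore compact.

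Apply Proposition \ref{split} to each $\Omega_v$. For $v\in S_0$ the group $\Omega_v$ is simply connected, so the local section extends to a continuous homomorphism. Its image $D_v$ is the derived group of $\pi^{-1}(\Omega_v)$, and is compact and normal in $\tGa$. Put $D_0=\prod_{v\in S_0}D_v$. For $v\notin S$, take an open normal subgroup $N_v<\Omega_v$ on which the section $s_v$ is a homomorphism. Then $D_v=s_v(\overline{[N_v,N_v]})$ is the closed derived group of $\pi^{-1}(N_v)$. It is compact and normal in $\tGa$, has open image in $\Omega_v$, and shrinks to $1$ with $N_v$.

Let $T\supset S_0$ be a finite set of places outside $S_1$. Put $\cE_T=\pi^{-1}(\prod_{v\in T}\Omega_v)$ and $D=\prod_{v\in T}D_v$. If $\Gamma$ has $r$ generators, then $\cE_T/D$ is a central extension of a finite $r$-generator group. Lifts of these generators generate a subgroup $H$ with the same commutators as $\cE_T/D$. By Schur's theorem $[H,H]$ is finite, so it embeds in the finite quotient of $H$ by a torsion-free central subgroup of finite index. Nikolov and Segal \cite{NS} proved that in a finite $r$-generator group every element of the derived group is a product of $k=k(r)$ commutators. Hence $[\cE_T,\cE_T]\subset X^kD$. Shrinking the $N_v$, we obtain
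\[
[\cE_T,\cE_T]\subset X^kD_0.
\]
The right side is compact and independent of $T$. The union of the $\cE_T$ is dense in $\tGa$, since $\pi$ is open. So the closed derived group of $\tGa$ is compact. It has finite index by (F2), and $\tGa$ is compact.

If $S_0$ is empty, then $\Omega$ is profinite. The image of $\tGa$ in a finite-dimensional unitary representation is then finite modulo its center, and so is finite by (F2). By the Peter--Weyl theorem, $\tGa$ is profinite. \qed

\section{Norm rigidity for isotropic groups}\label{sec3}
\subsection{Proof of Theorem \ref{main}}\label{sec31}
Let $G$ be isotropic. Fix a maximal $K$-split torus $A_0$ with centralizer $L_0$, and opposite minimal parabolic $K$-subgroups $P_0=L_0U_0$ and $L_0U_0^-$. For a non-divisible relative root $a$, let $U_a$ be the root group, which includes the root space of $2a$ if that is a root.

A maximal parabolic $K$-subgroup $P=LU\supset P_0$ corresponds to a simple relative root. The coefficient of this root defines a grading $\g=\bigoplus\g_j$. We recall (see \cite{ABS,BT}) that $\g_1$ is an irreducible $L$-module over $K$, that it generates the Lie algebra of $U$, and that $\g_{\pm1}$ generate $\g$. In particular $U/[U,U]=\g_1$, and $P$ acts on this space with kernel $Z(G)U$.

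Call a unipotent $K$-subgroup $V$ \emph{tame} if $\tau$ agrees with the adelic topology on $V(K)$. Theorem \ref{tame} of the appendix says that $U_0$ is tame, and hence so are its $G(K)$-conjugates. For each such conjugate $V$, the inclusion of $V(K)$ extends to a continuous homomorphism $\sigma:V(\A)\to\tG$. These maps agree on intersections and are compatible with conjugation by $G(K)$.

For a rational prime $p$ let $\A_p$ be the product of the $K_v$ with $v\mid p$ and $v\notin S$. We view $V(\A_p)$ as a subgroup of $V(\A)$, and write $u_p$ for the component of $u$ in it.

\begin{prop}\label{comm}
For distinct primes $p$ and $q$, the groups $\sigma(U_0(\A_p))$ and $\sigma(U_0^-(\A_q))$ commute.
\end{prop}
\begin{proof}
\textbf{Case 1: $\rk_KG\ge2$.} If $b\ne-a$, then $U_a$ and $U_b$ lie in one conjugate of $U_0$, so $\sigma(U_a(\A_p))$ commutes with $\sigma(U_b(\A_q))$. For $b=-a$, choose an ordering in which $a$ is positive and not simple. Then $\sigma(U_a(\A_p))$ lies in the group generated by the $\sigma(U_c(\A_p))$ with $c$ simple, and each of these commutes with $\sigma(U_{-a}(\A_q))$.

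\medskip\noindent\textbf{Case 2: $\rk_KG=1$.} We drop the subscript from $L_0$ and $U_0^\pm$. As $\rk_SG\ge2$, the group $L(\OO)$ has an element $t_0$ of infinite order; see Cases 2--4 in the proof of Theorem \ref{tame}. After passing to a power, $t_0$ lies in a pro-$p$ subgroup of $L(\A_p)$ and in a pro-$q$ subgroup of $L(\A_q)$. Choose integers $e_j$ tending to $1$ in $\Z_p$ and to $0$ in $\Z_l$ for all primes $l\ne p$. Then $t=\lim t_0^{e_j}$ exists in $L(\A)$, and
\[
t_p=t_0,\qquad t_q=1.
\]

Take $X\in\g_1(K)$ not fixed by $t_0$. The graded Jacobson--Morozov theorem gives a $K$-homomorphism $\SL_2\to G$ which sends the upper and lower elementary matrices to $x(r)=\exp(rX)$ and $y(r)=\exp(rY)$, with $Y\in\g_{-1}(K)$. The diagonal torus $h(r)$ maps into $L$ and is split, so it maps into the central torus $A_0$. For $d=q^{n!}$ we have in $\SL_2(\Q)$ the relation
\[
x\,y_n=y_n'\,h(d)\,x_n',\qquad x=x(1),\quad y_n=y(d-1),\quad y_n'=y(1-d^{-1}),\quad x_n'=x(d^{-1}).
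\]
Conjugating by $s\in L(K)$, which commutes with $h(d)$, gives
\[
{}^sx\cdot{}^sy_n=({}^sy_n'\,y_n'^{-1})\cdot x\,y_n\cdot(x_n'^{-1}\,{}^sx_n').
\]
Take $s=t_0^{e_j}$ and let $j\to\infty$. We get, in $\tG$,
\begin{equation}\label{key}
\sigma({}^tx)\,\sigma({}^ty_n)=\sigma({}^ty_n'\,y_n'^{-1})\cdot x\,y_n\cdot\sigma(x_n'^{-1}\,{}^tx_n').
\end{equation}

Now let $n\to\infty$. Then $d\to0$ at $q$, and $d\to1$ in the adeles away from $q$. The denominators of $x_n'$ and $y_n'$ do no harm, because $t_q=1$. Thus, adelically,
\[
y_n,\ {}^ty_n\to y:=y(-1)_q,\qquad {}^ty_n'\,y_n'^{-1}\to1,\qquad x_n'^{-1}\,{}^tx_n'\to\xi:=x^{-1}\,{}^tx .
\]
So \eqref{key} tends to $\sigma({}^tx)\sigma(y)=x\,\sigma(y)\sigma(\xi)$. In other words, $\sigma(\xi)$ commutes with $\sigma(y)$. Since $\xi_p=\lim\xi^{e_j}$, the same holds for $\sigma(\xi_p)$.

We have found $u=x^{-1}\,{}^{t_0}x\in U(K)$ and $u^-=y(-1)\in U^-(K)$, with non-zero images in $\g_1$ and $\g_{-1}$, such that $\sigma(u_p)$ commutes with $\sigma(u^-_q)$. By (F1) applied to the open cell $U^-LU$, the group $L(K)$ is dense in $L(\A_p)\times L(\A_q)$. So we may conjugate $u$ and $u^-$ by two independent elements of $L(K)$, and the commutation persists.

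The $L(K)$-conjugates of $u$ generate $U(K)$. Indeed, their images generate an additive subgroup of $\g_1(K)$ which is stable under $A_0(K)$. For some $e\geq 1$ this torus acts by all non-zero $e$-th powers, and these generate $K$ additively. The subgroup is therefore a $K$-subspace, so it is $\g_1(K)$ by irreducibility, and we conclude by nilpotence. The same applies to $u^-$. The proposition follows by density.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $c\in C$, and let $g_n\in G(K)$ tend to $c$. Fix $p$ with $\A_p\ne0$. Since $g_n\to1$ in $G(\A_p)$, for large $n$ we can write $g_n=y_nb_n$ with $y_n\in U_0^-(K)$ and $b_n\in P_0(K)$, both tending to $1$ in $G(\A_p)$. By Proposition \ref{comm}, the component of $y_n$ away from $p$ centralizes $\sigma(U_0(\A_p))$. Hence for $u\in U_0(\A_p)$,
\[
g_n\sigma(u)g_n^{-1}=\sigma((y_n)_p)\,\sigma({}^{b_n}u)\,\sigma((y_n)_p)^{-1}\longrightarrow\sigma(u).
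\]
So $C$ centralizes $\sigma(U_0(\A_p))$ for every $p$, and therefore centralizes $U_0(K)$. Theorem \ref{crit} applies. \qed

\subsection{Proof of Corollary \ref{lattice}}
By Margulis' arithmeticity theorem \cite{Ma} and Godement's criterion, the image of $\Lambda$ in the adjoint group has a finite-index subgroup isomorphic to one of the groups in Theorem \ref{main}. The strong dichotomy property passes to finite-index overgroups and to finite central extensions \cite[Lemmas 2.4 and 2.16]{PSS}. The last assertion holds because subgroups of profinite groups are residually finite. \qed

\subsection{Proof of Theorem \ref{ded}}
By \cite[Theorem 1.8(ii)]{PSS} it suffices to treat $\E_n(A)$. Let $\cE$ be its completion in a non-discrete norm, and write $e_{ij}(a)$ for the elementary matrices. By \cite[Lemma 2.2 and Theorem A.2]{PSS}, which do not use bounded generation, every ball about $1$ contains $e_{ij}(\mathfrak q)$ for some non-zero ideal $\mathfrak q$. So the $e_{ij}$ extend to continuous homomorphisms $\hat A\to\cE$ satisfying the Steinberg relations. Here $\hat A=\prod_\p A_\p$ is the product of the completions of $A$.

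Let $\cE_\p$ be generated by the $e_{ij}(A_\p)$. By the Steinberg relations these groups commute with each other, and together they generate a dense subgroup. We show below that each element of $\cE_\p$ is a product of boundedly many $e_{ij}(a)$ with $a\in A_\p$, the bound depending only on $n$. Then one fixed compact product $e_{i_1j_1}(\hat A)\cdots e_{i_mj_m}(\hat A)$ contains this dense subgroup, and so equals $\cE$. A group which is a finite product of profinite subgroups is profinite \cite[Section 2.1]{PSS}, so this will finish the proof.

Let $R=A_\p$, of residue characteristic $p$, and let $\phi:{\rm St}_n(R)\to\cE_\p$ be the natural surjection from the Steinberg group. By Gaussian elimination it remains to bound the lengths of elements of $B=\phi(K_2(n,R))$. We use the following facts \cite{DS,vdK,Mi}.
\begin{itemize}
\item For a discrete valuation ring $R$ and $n\ge3$, the group $K_2(n,R)=K_2(R)$ is central, is generated by the Steinberg symbols of pairs of units, and embeds in $K_2$ of the fraction field.
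\item If $R$ is complete with finite residue field, then $K_2(R)$ is an extension of a finite cyclic $p$-group by a divisible group (Moore's theorem).
\item $K_2(\F_q(t))$ is a torsion group without $p$-torsion, and $K_2(\F_q)=0$.
\end{itemize}
The image $c(u,v)\in B$ of the symbol of $u,v\in R^\times$ is continuous, antisymmetric and bimultiplicative, and has bounded length. It suffices to show that $c$ is onto.

In characteristic zero, $R^\times$ has finitely many topological generators $u_i$. The profinite group $\prod_ic(u_i,R^\times)$ contains every value of $c$, so it equals $B$. Thus $B$ has no non-trivial divisible subgroup, and is a cyclic $p$-group. It is then generated by a single $c(u,v)$, and consists of the elements $c(u^k,v)$.

In characteristic $p$ we have $R=\F_q[[t]]$. If $u,v\in R^\times$ are rational functions and $v\in1+tR$, then $c(u,v)$ has finite order prime to $p$ and lies in the pro-$p$ group $c(u,1+tR)$. So it is trivial. By continuity $c(R^\times,1+tR)=1$, and hence $B=1$. \qed

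\section{Norm rigidity for spin groups}\label{sec4}
\subsection{Generalities}
Let $G=\Spin(f)$ be as in Theorem \ref{spin}, acting on the $K$-space $V$. Write $x\cdot y$ for the bilinear form with $x\cdot x=f(x)$. All $K$-subspaces of $V$ are non-degenerate.

At a real place $v\in S_1$, both signs occur at least twice in a diagonalization of $f$, and one occurs at least four times. Choose $0\ne a\in V$ so that $\alpha=f(a)$ has the latter sign at each such place. Then
\begin{equation}\label{iso}
\text{for every $K$-plane $\Pi\ni a$, the space $\Pi^\perp$ is isotropic at every $v\in S_1$.}
\end{equation}
At the non-real places this holds because $\dim\Pi^\perp\ge5$. Hence the stabilizer $G_a$, and the pointwise stabilizer $\Spin(\Pi^\perp)$ of $\Pi$, have strong approximation in the sense of (F1). Subscripts $a$ and $b$ will denote stabilizers.

\begin{lem}\label{pair}
Let $b\in V$ be linearly independent of $a$. Every pair $(x,y)\in V^2$ in the orbit $\Omega(a,b)$ lies in the orbit $\Gamma(a,b)$.
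\end{lem}
\begin{proof}
The elements of $G$ carrying $(a,b)$ to $(x,y)$ form a torsor under $H=\Spin(\Pi^\perp)$, where $\Pi=\langle a,b\rangle$. By assumption it has a point $\omega\in\Omega$. It has points at the places of $S_1$ by Witt's theorem, since by \eqref{iso} the spinor norm of $\Pi^\perp$ is surjective there. By the Hasse principle for simply connected groups \cite[Theorem 6.6]{PlR} it has a $K$-point $g$. Approximating $g^{-1}\omega\in H(\A)$ by $h\in H(K)$, we get $gh\in\Gamma$.
\end{proof}

\begin{prop}\label{kneser}
The group $C$ lies in the closure of $\Gamma_a$ in $\tGa$.
\end{prop}
\begin{proof}
Let $c\in C$, and let $W$ be an open, symmetric, conjugation-invariant identity neighborhood in $\tGa$. We show that $c\in W^4\Gamma_a$. By Lemma \ref{open}, $\pi(W)$ is open, so there is $w\in W\cap\Gamma$ with $b=wa$ independent of $a$. Put $\beta=a\cdot b$, and let $X$ be the quadric $f=\alpha$.

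Choose a non-empty finite set $T\supset S_0$ of places outside $S_1$ such that the following holds at the remaining places $v\notin S_1$, which we call \emph{good}. The element $2\alpha$ is a unit, $\Omega_v$ is the spin group of a unimodular lattice $V_v^0$, and $a,b$ span a unimodular sublattice of it. At a good place, Witt's theorem over $\OO_v$ shows that $\Omega_v$ is transitive on the pairs in $V_v^0$ with the Gram matrix of $(a,b)$. There is no spinor obstruction, since the complement of $a,b$ contains a hyperbolic plane.

\medskip\noindent\textbf{Step 1. Moving into general position.}
The map $G_a\times G_b\to X$, $(h_1,h_2)\mapsto h_1h_2a$, is dominant. Indeed, $x\cdot a$ is non-constant on $G_ba$, and its generic level sets in $X$ are $G_a$-orbits. So for $v\in T$ there is an open set
\[
\mathcal V_v\subset(\Omega_v)_a(\Omega_v)_b\,a\subset X(K_v)
\]
with $a$ in its closure. We may assume that $x\cdot a\notin\{\pm\alpha,\ 2\beta^2/\alpha-\alpha\}$ on $\mathcal V_v$.

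The set of $\omega\in\pi(W)$ with $\omega_vb\in\mathcal V_v$ for all $v\in T$ is open. It is non-empty, since $w^{-1}b=a$ and the orbit maps are open. As $\pi(cW)=\pi(W)$, we can find $g\in\Gamma\cap cW$ with
\[
gb\in\mathcal V_v\quad(v\in T),\qquad ga\cdot a\ne\pm\beta .
\]
We claim that there is $h\in\Gamma_a$ such that $x=ghb$ lies in $\mathcal V_v$ for $v\in T$, and $x\not\equiv\pm a$ modulo every good $v$. The first condition holds when $h$ is near $1$ at $T$. If $x\equiv\pm a$ modulo $v$, then $\beta=ga\cdot x\equiv\pm ga\cdot a$. This leaves finitely many $v$, independent of $h$. At each of them the $(\Omega_v)_a$-orbit of $b$ has more than two points modulo $v$. So the claim follows from strong approximation in $G_a$.

\medskip\noindent\textbf{Step 2. Joining $x$ to $a$.}
Let $Y$ be the variety of $y\in X$ with $y\cdot a=y\cdot x=\beta$. It is a translate of the quadric
\[
f(z)=\alpha-\frac{2\beta^2}{\alpha+x\cdot a}\ne0,\qquad z\in\Pi^\perp,\quad \Pi=\langle a,x\rangle .
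\]
Consider the set of $y\in Y(\A)$ for which both $(a,y)$ and $(x,y)$ lie in $\Omega(a,b)$. At $v\in T$ this is an open condition. It is satisfied by $y=h_1b$, where $x=h_1h_2a$ with $h_1\in(\Omega_v)_a$ and $h_2\in(\Omega_v)_b$.

At a good place the condition just says $y\in V_v^0$, and it can be met as follows. The projection of $x$ to $a^\perp$ is primitive, so $a$ and $x$ lie in a unimodular sublattice of rank at most three, in which the two linear equations can be solved. The complement of this sublattice contains a hyperbolic plane, which we use to adjust $f(y)$.

Our set is thus open and non-empty. By \eqref{iso} and the Hasse--Minkowski theorem, $Y(K)\ne\emptyset$. The group $\Spin(\Pi^\perp)(\A)$ is transitive on $Y(\A)$, by Witt's theorem and because the stabilizer of a point is a spin group in at least four variables. So $Y(K)$ is dense in $Y(\A)$, and our set contains a rational point $y$.

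By Lemma \ref{pair} there are $\Gamma$-conjugates $w_1,w_2$ of $w$ with $y=w_1a=w_2x$. Also $x=g\cdot{}^hw\,a$. Hence $g\cdot{}^hw\in w_2^{-1}w_1\Gamma_a$, and $c\in gW\subset W^4\Gamma_a$.
\end{proof}

\subsection{Proof of Theorem \ref{spin}}
The reflection in $a$ induces a non-trivial $K$-automorphism $r$ of $G$ which fixes $G_a$ pointwise. It preserves $\tau$, so it extends to $\tG$. By Proposition \ref{kneser} it fixes $C$ pointwise. Since $C$ is normal, $\gamma^{-1}r(\gamma)$ centralizes $C$ for every $\gamma\in G(K)$. As $G$ is connected and $G(K)$ is Zariski dense, some of these elements are non-central. Theorem \ref{crit} applies. \qed

\section{Questions}\label{sec5}
The conjecture of \cite{PSS} is not proved here in full, and we point out what is missing.

\paragraph{1. Other anisotropic groups.}
\emph{Is $C$ central for every anisotropic group of higher rank?} For norms inducing the profinite topology this is the centrality of the congruence kernel, which is the main open part of Serre's conjecture. It would already be interesting to decide whether the congruence subgroup property implies the dichotomy property.

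\paragraph{2. Function fields and other rings.}
Propositions \ref{split} and \ref{comm} use characteristic zero in an essential way. \emph{Does Theorem \ref{main} hold over global function fields? Does Theorem \ref{ded} hold for all domains whose non-zero ideals have finite index?} For such domains which are not Dedekind, we do not improve on \cite[Theorem 1.8]{PSS}.

\appendix
\section{Production of unipotent elements}\label{app}
We keep the notation of Section \ref{sec31}. A \emph{neighborhood} will mean a symmetric $\Gamma$-invariant $\tau$-neighborhood of $1$ in $\Gamma$. Neighborhoods are Zariski dense by Lemma \ref{open}.

\begin{thm}\label{tame}
The group $U_0$ is tame.
\end{thm}

Each positive root group lies in the unipotent radical of a maximal parabolic $K$-subgroup $P=LU\supset P_0$, and as a variety $U_0$ is the product of these root groups. So it suffices to show that each such $U$ is tame.

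\begin{lem}\label{prod}
If every neighborhood contains an element of $P\setminus Z(G)U$, then $U$ is tame.
\end{lem}
\begin{proof}
Let $U^j$ be the subgroup with Lie algebra $\bigoplus_{i\ge j}\g_i$. We claim that for every neighborhood $W$, the image of $W\cap U^j$ in $\g_j(K)$ is an adelic neighborhood of $0$.

Fix $l_1,\dots,l_m\in L(K)$ whose images span the algebra generated by $L(K)$ in ${\rm End}(\g_1)$. By irreducibility, $\sum l_i\mathfrak w=\g_1$ for every non-zero $K$-subspace $\mathfrak w\subset\g_1$. If $p\in P\setminus Z(G)U$ lies in a small enough neighborhood, then $W$ contains all the products
\[
\prod_il_i[p,u_i]l_i^{-1},\qquad u_i\in U\cap\Gamma .
\]
Their images in $\g_1(K)$ are $\sum l_i(p-1)\bar u_i$, where $\bar u_i$ is the image of $u_i$. Surjective $K$-linear maps are adelically open, so the claim holds for $j=1$. To pass from $j$ to $j+1$, fix a basis $X_i$ of $\g_1(K)$. Use $\g_{j+1}=\sum[X_i,\g_j]$ and the products $\prod[\exp X_i,u_i]$ with $\tau$-small $u_i\in U^j(K)$.

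Now let $u_n\in U^j(K)$ tend to $1$ adelically. By the claim, for large $n$ there are $w_n\in U^j(K)$ with the same image in $\g_j$ and with $w_n\to1$ in $\tau$. Then $w_n^{-1}u_n\in U^{j+1}(K)$ tends to $1$ adelically. The lemma follows by descending induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
We verify the hypothesis of Lemma \ref{prod}. Let $W$ be a neighborhood. Take $g\in W$ in the big Bruhat cell, say $g=u_1\nu u_2$, where $u_i\in U_0(K)$ and $\nu$ represents the longest element $w_0$ of the relative Weyl group. If $u_2^{-1}tu_2\in\Gamma$, then $W^2$ contains
\begin{equation}\label{pt}
p(t):=[g,u_2^{-1}tu_2]=u_1\,{}^\nu t\,u_1^{-1}\cdot u_2^{-1}t^{-1}u_2 .
\end{equation}
For any $K$-subgroup $H$, this applies to all $t$ in a finite-index subgroup of $H(\OO)$.

\medskip\noindent\textbf{Case 1: $\rk_KG\ge2$.}
Let $b$ be a simple relative root of $L$, and take $1\ne t\in U_{-w_0b}$. Then $t\in U_0$ and ${}^\nu t\in U_{-b}$, so $p(t)\in P\setminus P_0$.

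\medskip
In the remaining cases $\rk_KG=1$ and $P=P_0$. For $t\in L$ we have $p(t)\in[\nu,t]U$.

\medskip\noindent\textbf{Case 2: $|S|\ge2$.}
Take $t\in A_0(\OO)$ of infinite order. Then $[\nu,t]=t^{-2}$ is non-central.

\medskip\noindent\textbf{Case 3: $S=\{v\}$ and $[L,L]$ is isotropic over $K_v$.}
Let $H$ be a $K$-simple factor of $[L,L]$ which is isotropic over $K_v$. Its arithmetic subgroups are Zariski dense. Since $L$ does not centralize $H$, we can choose $g\in W$ so that $\nu$ does not centralize $H$. As $H$ is connected, $[\nu,t]$ is non-central for some admissible $t\in H(\OO)$.

\medskip\noindent\textbf{Case 4: $S=\{v\}$ and $[L,L]$ is anisotropic over $K_v$.}
Here \eqref{pt} may give only elements of $U$, and more work is needed.

The connected center $Z$ of $L$ has $K_v$-rank at least two. Its dimension is the size of the distinguished orbit in the Tits index. In $K$-rank one this size is at most two \cite{Ti}. So $Z$ is two-dimensional and splits over a quadratic extension $K'/K$ in which $v$ splits. Over $K'$ it is a maximal split torus of $G$. The Galois involution exchanges the two simple roots $\alpha,\beta$, so the relative root system over $K'$ is $A_2$. Thus $\g_1=\g_\alpha\oplus\g_\beta$ and $\g_2=\g_{\alpha+\beta}$.

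Take an $\mathfrak{sl}_2$-triple $(X_\alpha,\alpha^\vee,X_{-\alpha})$ over $K'$, together with its Galois conjugate. They satisfy the Serre relations of $\mathfrak{sl}_3$ (cf.\ \cite[7.2]{BT}). We obtain a $K$-homomorphism with finite kernel $G'=\SU(h)\to G$, where
\[
h(x,y)=x_1\bar y_3+x_2\bar y_2+x_3\bar y_1\qquad(x,y\in K'^3).
\]
It maps the diagonal torus onto $Z$, the upper unitriangular group $U'$ into $U$, and the center of $U'$ into $[U,U]$. We omit this homomorphism from the notation.

Since $v$ splits, $K'$ has a unit $\eta$ of norm one and infinite order. Put $\eta_n=\eta^{n!}$ and
\[
t_n={\rm diag}(\eta_n,\eta_n^{-2},\eta_n).
\]
Then $t_n\to1$ adelically. The element $t_n$ commutes with $L$ and with the antidiagonal matrices of $G'$, hence with every $\nu$ as above. So \eqref{pt} becomes
\begin{equation}\label{pt2}
p(t_n)=u_2^{-1}[u_2u_1,t_n]u_2 .
\end{equation}
We shall prove that $t_n^6\to1$ in $\tau$. Since $t_n^6\in L\setminus Z(G)$, this will complete the proof.

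\medskip\noindent\emph{Step 1: $[U,U]$ is tame.}
Choose $g\in W$ with $u_2u_1\notin[U,U]$. The eigenvalues of $t_n$ on $\g_1$ are $\eta_n^{\pm3}$. So for large $n$, the element $p(t_n)\in W^2\cap U$ has a non-zero image $X\in\g_1(K)$. The $\alpha$-component of $X$ is non-zero, so $[X,\g_\beta]=\g_2$ by $\mathfrak{sl}_2$-theory. Hence the commutators $[p(t_n),u]\in W^4$, with $u\in U\cap\Gamma$, fill an adelic identity neighborhood in $[U,U](K)$.

\medskip\noindent\emph{Step 2: $[\gamma,t_n]\to1$ in $\tau$ for every $\gamma\in G'(K)$.}
Let $\norm{\cdot}$ be a norm on $\Gamma$ inducing $\tau$. Write the elements of $U'(K)$ as
\[
u=\begin{pmatrix}1&-\bar b&a\\0&1&b\\0&0&1\end{pmatrix},\qquad a+\bar a+b\bar b=0.
\]
Put $\delta(b)=\limsup_n\norm{[u,t_n]}$. This depends only on $b=b(u)$, as $t_n$ commutes with the center of $U'$. By Step 1, conjugating $[u,t_n]$ by a fixed element of $U'(K)$ changes it by a sequence tending to $1$ in $\tau$. It follows that $\delta$ is subadditive on $K'$.

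For $g=u_1\nu u_2$ in the big cell of $G'(K)$ put
\[
\xi(g)=b(u_2u_1)=g_{21}/g_{31}-\overline{g_{32}/g_{31}} .
\]
If $g$ maps into $\Gamma$, then \eqref{pt2} gives $\delta(\xi(g))\le2\norm g$.

Fix $u$ with $b\ne0$. For $0\ne s\in K'$ with $\bar s=-s$, let $z(s)\in G'(K)$ be the elementary matrix with entry $s$ in position $(3,1)$. The entries of ${}^{z(s)}u$ in positions $(3,1)$, $(2,1)$, $(3,2)$ are $-s^2a$, $-sb$, $-s\bar b$. Therefore
\[
\xi([z(s),u])=\frac bs\Big(\frac1a+\frac1{\bar a}\Big)-b .
\]
Adding the values at $s$ and $-s$ we get, for $s$ adelically small,
\[
\delta(-2b)\le2\norm{[z(s),u]}+2\norm{[z(-s),u]}.
\]
The $z(s)$ lie in a conjugate of the center of $U'$. By Step 1 the right side tends to $0$ as $s\to0$ adelically. Hence $\delta=0$. The $\gamma$ satisfying Step 2 form a group, which contains $U'(K)$ and the antidiagonal matrices. So it is all of $G'(K)$.

\medskip\noindent\emph{Step 3: $t_n^6\to1$ in $\tau$.}
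Consider the group of sequences in $G(K)$ tending to $1$ adelically, modulo those tending to $1$ in $\tau$. The latter form a normal subgroup by Lemma \ref{tau}. For a non-isotropic $x\in K'^3$, let $\mathbf t_x$ be the class of the sequence in $G'(K)$ acting by $\eta_n^{-2}$ on $x$ and by $\eta_n$ on $x^\perp$. For every orthogonal basis $x,y,z$ we have $\mathbf t_x\mathbf t_y\mathbf t_z=1$.

Let $\mathbf t$ be the class of $(t_n)$. By Witt's theorem and Step 2, $\mathbf t_x=\mathbf t$ whenever $h(x,x)=1$. Since $h\cong\langle1,1,-1\rangle$, it follows that $\mathbf t_z=\mathbf t^{-2}$ whenever $h(z,z)=-1$.

The only archimedean place of $K$ splits in $K'$. By Landherr's theorem, hermitian forms for $K'/K$ are then classified by dimension and discriminant. In particular $h\cong\langle-1,-1,-1\rangle$. This orthogonal basis gives $\mathbf t^{-6}=1$, as required.
\end{proof}

\end{document}
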